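\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=22mm]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Zh}{\widehat{Z}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\med}{\mathrm{med}}
\newcommand{\half}{\mathrm{half}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}

\begin{document}

\title[Borel resummation for plumbed homology spheres]{Borel resummation of Ohtsuki series and homological blocks for plumbed homology spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

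\begin{abstract}
Gukov--Mari\~no--Putrov conjectured that the homological block of a homology sphere is the Borel resummation of its Ohtsuki series. Costin--Garoufalidis conjectured that the radial limits of this resummation are the Witten--Reshetikhin--Turaev (WRT) invariants. Both statements are known for Seifert homology spheres. We disprove both conjectures, and we show that the half-sum of the lateral Borel sums is a $q$-series for no other negative definite plumbed homology sphere. We then prove a corrected statement for all negative definite plumbed homology spheres. With \'Ecalle's Brownian average in place of the median, the expansions of Habiro's invariant at all roots of unity resum to one explicit $q$-series, whose radial limits are the WRT invariants. The proof expresses every branch of the Borel transform through one rational function.
\end{abstract}

\maketitle
\tableofcontents

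\section{Introduction}\label{sec:intro}

This paper concerns the recovery of quantum invariants from their perturbative expansions. For an integral homology sphere $M$, Habiro \cite{Hab} unified the $\mathrm{SU}(2)$ Witten--Reshetikhin--Turaev (WRT) invariants into one invariant $J_M(q)$. It has a value and a formal Taylor expansion
\[
J_{M,\zeta}(h):=J_M(\zeta e^{-h})\in\C[[h]]
\]
at each root of unity $\zeta$. The series $J_{M,1}$ is the Ohtsuki series \cite{Oht}. These series usually diverge, and one asks for a holomorphic function behind them.

Two conjectures propose Borel resummation as the answer. Costin--Garoufalidis \cite{CG} conjectured that the median Borel sum of the Ohtsuki series has the WRT invariants as its radial limits. Gukov--Mari\~no--Putrov \cite{GMP} proposed that the resummation is a $q$-series, the homological block, which Gukov--Pei--Putrov--Vafa \cite{GPPV} then defined for negative definite plumbed manifolds.

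For Seifert homology spheres, Andersen--Misteg{\aa}rd \cite{AM} proved the second conjecture. Andersen--Han--Li--Misteg{\aa}rd--Sauzin--Sun \cite{AHL} obtained the median summation and the radial limits at all roots of unity for the same manifolds, and announced that the expansions are those of Habiro's invariant. The knot version of the first conjecture is known for families of torus knots \cite{CG,CFGOW}. For general negative definite plumbed manifolds, Murakami proved that the radial limits of homological blocks give the WRT invariants \cite{M1,M2} and established their quantum modularity \cite{M3}. To our knowledge, neither resummation conjecture has been decided for a non-Seifert plumbed homology sphere.

We now fix the setting. Let $\Gamma$ be a tree with vertex set $V$ and integer weights $w_v$, whose linking matrix $W$ is negative definite and unimodular. Let $M$ be the plumbed homology sphere. Put $B:=-W$ and $\Delta:=\sum_v(w_v+3)$. We write $B(x):={}^t\!xBx$, and similarly for other symmetric matrices. For $\varepsilon\in\{\pm1\}^V$, expand
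\[
F(y):=\prod_{v\in V}(2i\sin y_v)^{2-\deg v}=\sum_{m\in\Z^V}c^\varepsilon_m e^{im\cdot y}
\qquad(\varepsilon_v\IM y_v>0\text{ for all }v),
\]
and set
\[
\Zh^\varepsilon_\Gamma(q):=q^{-\Delta/4}\sum_m c_m^\varepsilon q^{B^{-1}(m)/4},
\qquad
\Zh_\Gamma(q):=2^{-|V|}\sum_\varepsilon\Zh^\varepsilon_\Gamma(q).
\]
The series $\Zh_\Gamma$ is the homological block, normalised as in \cite{M1}.

The Borel transform of $J_{M,1}$ has singularities on the positive axis, so a resummation must average over paths which avoid them. The usual choices are the half-sum $\cS_\half$ of the two lateral sums and \'Ecalle's median sum $\cS_\med$; see \S\ref{subsec:borel}. With $\cS$ denoting either of them, the conjectures specialise as follows.

\begin{conj}[Gukov--Mari\~no--Putrov \cite{GMP}]\label{conj:GMP}
For $q=e^{-h}$, one has
\[
\cS J_{M,1}(h)=\frac{\Zh_\Gamma(q)}{2(q^{1/2}-q^{-1/2})}.
\]
\end{conj}

\begin{conj}[Costin--Garoufalidis {\cite[\S1]{CG}}]\label{conj:CG}
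The function $\cS J_{M,1}(-2\pi i\tau)$ extends holomorphically to $\IM\tau>0$, and its radial limit at each $\alpha\in\Q\smallsetminus\{0\}$ is $J_M(e^{2\pi i\alpha})$.
\end{conj}

Our first theorem disproves both conjectures for both choices of $\cS$. By a \emph{$q$-series} we mean an element of $q^c\C[[q]]$, $c\in\Q$, which converges for $0<|q|<1$.

\begin{thm}\label{thm:false}
\begin{enumerate}
\item If $M$ is not Seifert fibered, then $\cS_\half J_{M,1}$ is not a $q$-series. Hence Conjecture \ref{conj:GMP} holds for $\cS_\half$ if and only if $M$ is Seifert fibered.
\item Let $\Gamma$ consist of two adjacent vertices of weights $-7$ and $-1$, each joined to two leaves of weights $-2$ and $-3$. Put $q=e^{2\pi i\tau}=e^{-h}$ and $f(\tau):=q^{-5/12}\Zh_\Gamma(q)$. Then
\[
\cS_\half J_{M,1}=\cS_\med J_{M,1}
=\frac{q^{5/12}}{2(q^{1/2}-q^{-1/2})}\Bigl(f(\tau)-\frac i\tau f\Bigl(-\frac1\tau\Bigr)\Bigr).
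\]
Conjecture \ref{conj:GMP} fails, and Conjecture \ref{conj:CG} fails at $\alpha=2/k$ for every odd $k\ge3$.
\end{enumerate}
\end{thm}

Our second theorem identifies an average which does give a $q$-series. The \emph{Brownian sum} $\cS_\Br$ of \'Ecalle \cite{EM,Men} passes above a singular point $\omega$ when a Brownian motion is positive at time $\omega$, and below it otherwise. Let $\Omega_\varepsilon$ be the normalised solid angle of the orthant $\{\varepsilon_vy_v>0\}$ for the metric $B$, so that $\sum_\varepsilon\Omega_\varepsilon=1$. Put
\[
\Zh^\Br_\Gamma(q):=\sum_\varepsilon\Omega_\varepsilon\Zh^\varepsilon_\Gamma(q).
\]

\begin{thm}\label{thm:main}
For every $\Gamma$ as above and every root of unity $\zeta$, the series $J_{M,\zeta}$ is summable and
\[
\cS_\Br J_{M,\zeta}(h)=\frac{\Zh^\Br_\Gamma(q)}{2(q^{1/2}-q^{-1/2})},\qquad q=\zeta e^{-h}.
\]
The right-hand side is a Laurent series in $q$ which converges for $0<|q|<1$. Its non-tangential asymptotic expansion at $\zeta$ is $J_{M,\zeta}$. In particular, Conjecture \ref{conj:CG} holds for $\cS_\Br$.
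\end{thm}

Thus $\Zh^\Br_\Gamma$ is a topological invariant determined by the Ohtsuki series. For a star-shaped graph, all $\Zh_\Gamma^\varepsilon$ coincide and $\Zh^\Br_\Gamma=\Zh_\Gamma$. For the graph in Theorem \ref{thm:false}(2), we will find
\begin{equation}\label{eq:eta}
\Zh^\Br_\Gamma(q)=\Zh_\Gamma(q)-\frac{2\arctan 6}{\pi}\,q^{1/2}\prod_{j\ge1}(1-q^j)^2,
\end{equation}
so Conjecture \ref{conj:GMP} fails for $\cS_\Br$ too. We make no claim about knots or indefinite plumbings.

Our method grows out of the key idea of Murakami \cite{M1}. He observed that the asymptotic coefficients of a weighted sum over an orthant do not depend on the test function. They can therefore be read from a rational function, whose holomorphy makes the unwanted ones vanish. We extend this comparison from coefficients to the whole Borel transform. Using the test function $(\xi-B(y))_+^s$, we write each branch as an integral of the same rational function over a cycle. Holomorphy shows that all orthants give the same expansion, and the choice of average then determines their weights. Brownian motion enters through Pythagoras' theorem: along a flag of polar subspaces, the points nearest to the origin have orthogonal increments.

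Several tools come from elsewhere. The induction along the tree in \S\ref{subsec:hol} is a version of the pruning in \cite{M2}. The $p$-adic comparison of Gauss sums with Gaussian integrals goes back to Ohtsuki and Rozansky \cite{Oht,Roz}. Moving contours to nearest points follows the residue calculus of Langlands and Heckman--Opdam \cite{HO}. Arctangent multiples of theta functions, as in \eqref{eq:eta}, also occur in the work of Bringmann--Kaszian--Milas--Nazaroglu \cite{BKMN} on rank two false theta functions.

Section \ref{sec:notation} collects notation. Section \ref{sec:exp} computes the expansions at roots of unity. Section \ref{sec:cycles} treats the combinatorics of cycles, and Section \ref{sec:borel} relates cycles to Borel sums. Section \ref{sec:proof} proves the two theorems.

\section{Basic notations}\label{sec:notation}

This section introduces the objects used in the rest of the paper.

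\subsection{Homological blocks and WRT invariants}

\begin{lem}\label{lem:laurent}
Each $\Zh^\varepsilon_\Gamma$ lies in $q^{1/2}\Z((q))$ and converges for $0<|q|<1$.
\end{lem}

\begin{proof}
The integers $c^\varepsilon_m$ grow polynomially, which gives convergence. They vanish unless $m\equiv\delta:=(\deg v)_v \bmod 2$, and then $B^{-1}(m)\equiv B^{-1}(\delta)\bmod4$. The vector $w=(w_v)_v$ is characteristic, so $B^{-1}(w)\equiv|V|\bmod 8$ by van der Blij's lemma. From $\delta=-B\mathbf 1-w$ we get
\[
B^{-1}(\delta)=\sum_vw_v-2(|V|-1)+B^{-1}(w)\equiv\Delta+2\bmod 4.\qedhere
\]
\end{proof}

By Habiro \cite{Hab}, one can write $J_M=\sum_{j\ge0}a_j(q)(1-q)\cdots(1-q^j)$ with $a_j\in\Z[q]$. Moreover $J_M(1)=1$, and $J_M(e^{2\pi i/k})$ is the WRT invariant normalised to be $1$ for $S^3$. For a primitive $4k$-th root of unity $\varpi$, let
\[
\cG(\varpi):=\sum_{\mu\in(\Z/2k)^V}\varpi^{-B(\mu)}.
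\]
Reciprocity \cite{DT} gives $\cG(e^{2\pi i/4k})=(2k)^{|V|/2}e^{-\pi i|V|/4}$. The surgery formula \cite[(A.12)]{GPPV} and its Galois conjugates therefore read, for $k\ge3$,
\begin{equation}\label{eq:WRT}
2\varpi^{\Delta}(\varpi^2-\varpi^{-2})J_M(\varpi^4)
=\frac1{\cG(\varpi)}\sum_{\substack{\mu\in(\Z/2k)^V\\ k\nmid\mu_v\text{ for all }v}}
\varpi^{-B(\mu)}\prod_v(\varpi^{2\mu_v}-\varpi^{-2\mu_v})^{2-\deg v}.
\end{equation}

\subsection{Borel sums and averages}\label{subsec:borel}

The Borel transform of $\varphi=\sum_ja_jh^j\in\C[[h]]$ is $\widehat\varphi(\xi):=\sum_ja_j\xi^j/j!$. Given $0<r<c$ and $\sigma\colon c\Z_{>0}\to\{\pm1\}$, let
\[
U_\sigma:=\{\xi\in\C\mid\dist(\xi,\R_{\ge0})<r\}\smallsetminus\bigcup_{\omega\in c\Z_{>0}}\bigl(\omega-i\sigma(\omega)\R_{\ge0}\bigr).
\]
Let $\gamma_\sigma\subset U_\sigma$ follow $\R_{\ge0}$ and avoid each $\omega$ by a semicircle of a fixed small radius. It passes above $\omega$ exactly when $\sigma(\omega)=1$.

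We call $\varphi$ \emph{summable} if there are $c,r,C$ such that $\widehat\varphi$ extends holomorphically to every $U_\sigma$, with
$|\widehat\varphi(\xi)|\le Ce^{C|\xi|}\dist(\xi,\partial U_\sigma)^{-C}$. For small $h>0$, we then put
\[
\cS_\sigma\varphi(h):=\frac1h\int_{\gamma_\sigma}e^{-\xi/h}\widehat\varphi(\xi)\,d\xi .
\]
An averaged sum is the expectation of $\cS_\sigma\varphi$ for a random $\sigma$, continued analytically in $h$ where possible. We use three of \'Ecalle's averages \cite{EM,Men}.
\begin{itemize}
\item For $\cS_\half$, the function $\sigma$ is the constant $1$ or $-1$, each with probability $1/2$.
\item For $\cS_\med$, draw $x\in[0,1]$ from the arcsine law, and then take the $\sigma(\omega)$ independently, equal to $1$ with probability $x$.
\item For $\cS_\Br$, put $\sigma(\omega):=\sgn b(\omega)$, where $b$ is a standard Brownian motion with $b(0)=0$.
\end{itemize}
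None of these sums changes when $c\Z_{>0}$ is refined.

\begin{lem}\label{lem:module}
Summable series form a module over the ring $\C\{h\}$ of convergent series, and each $\cS_\sigma$ is $\C\{h\}$-linear. If $h\varphi$ is summable and $\varphi\in\C[[h]]$, then $\varphi$ is summable.
\end{lem}

\begin{proof}
The Borel transform of $(\sum_jc_jh^j)\varphi$ is $c_0\widehat\varphi+E*\widehat\varphi$, where $E(\xi)=\sum_{j\ge1}c_j\xi^{j-1}/(j-1)!$ is entire of exponential type. Computing the convolution along paths in $U_\sigma$ gives the bound, and Fubini's theorem along $\gamma_\sigma$ gives linearity. Division by $h$ differentiates the Borel transform, so the last claim follows from Cauchy's estimate.
\end{proof}

\subsection{Gaussian integrals}\label{subsec:gauss}

A \emph{Gaussian datum} $(B,\Phi)$ consists of a positive definite rational symmetric $n\times n$ matrix $B$ and a finite sum $\Phi$ of products $\prod_{v=1}^n\Phi_v(y_v)$. Here each $\Phi_v$ is a rational function of $e^{iy_v/P}$ whose poles in $y_v$ lie in $\Lambda:=\frac\pi k\Z$, for some positive integers $P$ and $k$. For $\varepsilon\in\{\pm1\}^n$ and $\RE h>0$, put
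\[
I_\varepsilon(h):=\frac{\sqrt{\det B}}{(\pi h)^{n/2}}\int_{\R^n+i\varepsilon}e^{-B(y)/h}\Phi(y)\,dy .
\]
If $\Phi$ is replaced by a Laurent monomial of total degree $j$, the integral is a multiple of $h^{j/2}$. Integrating the Laurent expansion of $\Phi$ at $0$ term by term thus defines the \emph{formal integral} $\varphi_\varepsilon\in\C((h^{1/2}))$.

\section{Calculations of expansions at roots of unity}\label{sec:exp}

In this section, $B=-W$. Fix a root of unity $\zeta$ of order $k\ge1$ and a primitive $4k$-th root of unity $\varpi=e^{2\pi ia/4k}$ with $\varpi^4=\zeta$. Put $t:=e^{-h/4}$ and $q^{1/4}:=\varpi t$. We use the Gaussian datum with
\begin{equation}\label{eq:Phi}
\Phi(y):=\frac1{\cG(\varpi)}\sum_{\mu\in(\Z/2k)^V}\varpi^{-B(\mu)}F\Bigl(y+\frac{\pi a\mu}k\Bigr).
\end{equation}
Completing the square in $\mu$ gives $\Phi=\sum_mc^\varepsilon_m\varpi^{B^{-1}(m)}e^{im\cdot y}$ on $\R^V+i\varepsilon$. The normalised Gaussian integral of $e^{im\cdot y}$ is $t^{B^{-1}(m)}$. Hence
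\begin{equation}\label{eq:IZ}
I_\varepsilon(h)=q^{\Delta/4}\Zh^\varepsilon_\Gamma(q).
\end{equation}
The goal of this section is the following identity.

\begin{prop}\label{prop:habiro}
For every $\varepsilon$, we have $\varphi_\varepsilon=2q^{\Delta/4}(q^{1/2}-q^{-1/2})J_{M,\zeta}(h)$.
\end{prop}

\subsection{Holomorphy}\label{subsec:hol}

Choose a root $o$ of $\Gamma$. Write $v'$ for the parent of $v$, and $u\prec v$ if $u$ is a child of $v$. Define $\beta_v:=-w_v-\sum_{u\prec v}\beta_u^{-1}$. With $y_{o'}:=0$, we have
\begin{equation}\label{eq:squares}
B(y)=\sum_v\beta_v(y_v-y_{v'}/\beta_v)^2,\qquad\beta_v>0,\qquad\prod_v\beta_v=1 .
\end{equation}
For a single variable $y$, put $z:=e^{iy}$, so that $\C[[y,h]]=\C[[z-1,t-1]]$. Formal Gaussian integration defines an operator on this ring:
\[
(T_\beta f)(y):=\sqrt{\frac\beta{\pi h}}\int e^{-\beta(x-y/\beta)^2/h}f(x)\,dx=\bigl(e^{h\partial^2/4\beta}f\bigr)(y/\beta).
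\]
It is $\C[[h]]$-linear and $(y,h)$-adically continuous. It commutes with $y\mapsto-y$, and $T_\beta z^l=t^{l^2/\beta}z^{l/\beta}$.

For $\mu\in\Z/2k$, put $D_\mu:=\varpi^{2\mu}z-\varpi^{-2\mu}z^{-1}$. Starting from the leaves, define
\begin{equation}\label{eq:rec}
f_v(\mu):=D_\mu^{2-\deg v}\prod_{u\prec v}g_u(\mu),\qquad
g_v(\mu'):=\sum_{\mu\in\Z/2k}\varpi^{w_v\mu^2+2\mu\mu'}\,T_{\beta_v}f_v(\mu).
\end{equation}

\begin{lem}\label{lem:hol}
Each $f_v(\mu)$ lies in $\C[[y,h]]$, and it vanishes at $y=0$ if $k\mid\mu$. For every $\varepsilon$, we have $\varphi_\varepsilon=\cG(\varpi)^{-1}g_o(0)|_{y=0}$.
\end{lem}

\begin{proof}
We prove by induction also that, for $v\ne o$, both $f_v$ and $g_v$ are odd under $(\mu,y)\mapsto(-\mu,-y)$. Write
\[
f_v(\mu)=D_\mu^{e}\prod_{u\prec v}\frac{g_u(\mu)}{D_\mu},
\]
where $e=1$ for $v\ne o$ and $e=2$ for $v=o$. If $k\nmid\mu$, then $D_\mu$ is a unit. If $k\mid\mu$, then $D_\mu=\pm(z-z^{-1})$ and $\mu=-\mu$ in $\Z/2k$. In that case $g_u(\mu)$ is odd in $y$, hence divisible by $D_\mu$. In both cases the quotients are power series, even under the involution. This proves the claims for $f_v$, and the oddness of $g_v$ follows from \eqref{eq:rec}.

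To compute $\varphi_\varepsilon$, substitute $y=h^{1/2}x$. The coefficient of each power of $h^{1/2}$ is the Gaussian integral of a Laurent polynomial in $x$. By \eqref{eq:squares}, we may sum over $\mu_v$ and integrate over $x_v$ successively, from the leaves to the root. At $v$, the function to be integrated is $f_v(\mu_v)$. It has no pole, so the integration acts as $T_{\beta_v}$ for either sign $\varepsilon_v$.
\end{proof}

\subsection{Comparison with Habiro's invariant}

\begin{proof}[Proof of Proposition \ref{prop:habiro}]
Let $p\nmid2k$ be a prime at which all $\beta_v$ are units, and put $R:=\Z_{(p)}[\varpi][[z-1,t-1]]$. The formula for $T_\beta z^l$ and continuity show that each $T_{\beta_v}$ preserves $R$. The element $D_\mu$ is a unit of $R$ if $k\nmid\mu$, and is $z-1$ times a unit otherwise. Also $\cG(\varpi)$ is a unit. Hence $f_v(\mu)$, $g_v(\mu)$ and $\varphi_\varepsilon$ lie in $R$.

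Embed $\overline\Q$ in $\overline\Q_p$, and let $\varpi_p$ be a primitive $p$-th root of unity. Every $f\in R$ converges at $t=\varpi_p$, $z=\varpi_p^{2\nu}$ for $\nu\in\Z/p$. Denote its value by $f[\nu]$. For $\beta=\beta_v$, we have
\[
(T_\beta f)[\nu']=\frac{\sum_{\nu\in\Z/p}\varpi_p^{-\beta(\nu-\nu'/\beta)^2}f[\nu]}{\sum_{\nu\in\Z/p}\varpi_p^{-\beta\nu^2}} .
\]
Indeed, this holds for $f=z^l$ by completing the square, and in general by linearity and continuity.

Apply this formula at every step of \eqref{eq:rec}. The terms with $k\mid\mu$ and $\nu=0$ vanish by Lemma \ref{lem:hol}, and $D_\mu[\nu]\ne0$ in all other terms. By \eqref{eq:squares}, the exponents of $\varpi_p$ add up to $-B(\nu)$, and the denominators multiply to $\sum_{\nu\in(\Z/p)^V}\varpi_p^{-B(\nu)}$. The Chinese remainder theorem now identifies $\varphi_\varepsilon|_{t=\varpi_p}$ with the right-hand side of \eqref{eq:WRT} for the primitive $4kp$-th root $\varpi\varpi_p$.

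On the other hand, Habiro's expansion shows that $J_M(\zeta t^4)$ lies in $\Z[\zeta][[t-1]]$ and takes the value $J_M(\zeta\varpi_p^4)$ at $t=\varpi_p$. So the difference of the two sides in the proposition is a series in $\Q(\varpi)[[t-1]]$ which, for all large $p$, is $p$-integral and vanishes at $t=\varpi_p$. Its first non-zero coefficient would lie in a prime above $p$ for all large $p$. Hence the difference is zero.
\end{proof}

\section{Integration cycles and Brownian motion}\label{sec:cycles}

This section and the next apply to any Gaussian datum. We write $\langle x,y\rangle:={}^t\!xBy$ and $|y|^2:=B(y)$.

\subsection{Two bases of cycles}

A \emph{flat} is a set
\[
L=\{y\in\R^n\mid y_v=\lambda_v(L)\text{ for }v\in I(L)\},
\]
where $I(L)\subset\{1,\dots,n\}$ and $\lambda_v(L)\in\Lambda$. Let $p_L$ be the point of $L$ nearest to $0$, and put $\omega_L:=|p_L|^2$. Then
\begin{equation}\label{eq:foot}
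\langle y,p_L\rangle=\omega_L\qquad(y\in L).
\end{equation}
Since $B$ is rational, all $\omega_L$ lie in $c\Z_{\ge0}$ for some $c>0$. The number of flats with $\omega_L\le T$ grows polynomially in $T$.

A \emph{cycle} is a formal sum $X=\sum_Lx_L[L]$ with bounded real coefficients. The symbol $[L]$ stands for the product of small counterclockwise circles around $\lambda_v(L)$ for $v\in I(L)$ and of the lines $\R+i0$ for $v\notin I(L)$. A line which passes below some points of $\Lambda$ and above the others is $\R+i0$ plus the circles around the former. In particular, $\R^n+i\varepsilon$ corresponds to
\[
R_\varepsilon:=\sum_{L:\ \varepsilon_v=-1\text{ for all }v\in I(L)}[L].
\]
For $x\in L$, define
\[
C_L^\pm(x):=\sum_{\substack{L'\subset L\\ \pm(x_v-\lambda_v(L'))>0\text{ for }v\in I(L')\smallsetminus I(L)}}[L'],
\qquad C_L^\pm:=C_L^\pm(p_L).
\]
In $C_L^\pm(x)$, the $v$-th line crosses the real axis at $x_v$ with slope of sign $\pm$. It passes above $x_v$ if $x_v\in\Lambda$.

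Both families $(C_L^\pm)_L$ are unitriangular with respect to $([L])_L$, and each flat lies in at most $2^n$ flats. So every cycle has unique expansions
\[
X=\sum_La_L^+C_L^+=\sum_La_L^-C_L^-
\]
with bounded coefficients. Each $a_L^\pm$ depends only on the $x_{L'}$ with $L'\supset L$. The cycle $C_L^\pm-[L]$ never involves a flat through $0$, so $a_L^+=a_L^-=x_L$ whenever $0\in L$.

\begin{lem}\label{lem:support}
If $C^\pm_{L'}$ occurs in the expansion of $C_L^\pm(x)$, then $\langle x,p_{L'}\rangle\ge\omega_{L'}$.
\end{lem}

\begin{proof}
We use induction on $\dim L$. If $p_{L'}=p_L$, equality holds by \eqref{eq:foot}. Assume $p_{L'}\ne p_L$.

Move $x$ to $p_L$ along a segment. The cycle changes only at the finitely many points $x'$ where a non-constant coordinate meets $\Lambda$. There, some of its lines gain or lose the circle around $x'_v$. So $C_L^\pm(x)-C_L^\pm$ is a finite combination of cycles $C^\pm_{L''}(x')$ with $x'\in L''\subsetneq L$ and $x'$ on the segment. By induction, the affine function $y\mapsto\langle y,p_{L'}\rangle-\omega_{L'}$ is non-negative at one such $x'$. At $p_L$ it equals $\omega_L-\omega_{L'}<0$. Hence it is non-negative at $x$.
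\end{proof}

\subsection{Cycles determined by signs}

Write $C_L^+=C_L^--\sum_{L'\subsetneq L}s(L,L')C^-_{L'}$. The numbers $s(L,L')$ are bounded. By \emph{initial data} we mean real numbers $a=(a_L)_{L\ni0}$.

\begin{lem}\label{lem:chain}
Let $a$ be initial data, and choose a sign $\varsigma(L)$ for each flat $L\not\ni0$. There is a unique cycle $X(a,\varsigma)$ with $a_L^\pm=a_L$ for $L\ni0$ and $a_L^{\varsigma(L)}=0$ for $L\not\ni0$. Its coefficients are bounded uniformly in $\varsigma$. For $L\not\ni0$,
\begin{equation}\label{eq:chain}
a_L^+=\sum_{\substack{L_0\supsetneq\dots\supsetneq L_j=L\\ 0\in L_0,\ 0\notin L_1}}a_{L_0}\prod_{l=1}^js(L_{l-1},L_l)\,\mathbf 1[\varsigma(L_l)=-1].
\end{equation}
\end{lem}

\begin{proof}
The two expansions are related by $a_L^-=a_L^+-\sum_{L'\supsetneq L}a_{L'}^+s(L',L)$. The condition at $L\not\ni0$ is therefore equivalent to
\[
a_L^+=\mathbf 1[\varsigma(L)=-1]\sum_{L'\supsetneq L}a_{L'}^+s(L',L).
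\]
This recursion has the unique solution \eqref{eq:chain}.
\end{proof}

For $\sigma\colon c\Z_{>0}\to\{\pm1\}$, we write $X(a,\sigma)$ for the cycle with $\varsigma(L)=\sigma(\omega_L)$. We also put $a_L(\varepsilon):=\mathbf 1[\varepsilon_v=-1\text{ for all }v\in I(L)]$ for $L\ni0$.

\begin{lem}\label{lem:shift}
Let $Y\in\R^n$ have non-zero coordinates, with signs $\varepsilon$. Suppose $\varsigma_Y(L):=\sgn\langle Y,p_L\rangle$ is non-zero for all $L\not\ni0$. Then $R_\varepsilon=X(a(\varepsilon),\varsigma_Y)$.
\end{lem}

\begin{proof}
The initial data agree by definition. Fix $L\not\ni0$. For large $T$, the cycles $R_\varepsilon$ and $C^\pm_{\R^n}(\mp TY)$ have the same coefficient at each flat containing $L$, so they have the same $a_L^\pm$. If $a_L^\pm\ne0$, Lemma \ref{lem:support} gives $\mp T\langle Y,p_L\rangle\ge\omega_L>0$. Thus $a_L^{\varsigma_Y(L)}=0$.
\end{proof}

The next identity is the central step. The solid angles $\Omega_\varepsilon$ are defined as in Section \ref{sec:intro}.

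\begin{prop}\label{prop:brown}
Let $\bar a:=\sum_\varepsilon\Omega_\varepsilon a(\varepsilon)$, and let $\sigma(\omega)=\sgn b(\omega)$ for a standard Brownian motion $b$. Then, coefficient by coefficient,
\[
\mathbb E\,X(\bar a,\sigma)=\sum_\varepsilon\Omega_\varepsilon R_\varepsilon .
\]
\end{prop}

\begin{proof}
Let $Y$ be a Gaussian vector with density proportional to $e^{-|y|^2/2}$. Its signs equal $\varepsilon$ with probability $\Omega_\varepsilon$. By Lemma \ref{lem:shift}, the right-hand side is $\mathbb E\,X(a(\sgn Y),\varsigma_Y)$.

Fix a chain $L_0\supsetneq\dots\supsetneq L_j$ in \eqref{eq:chain}. By \eqref{eq:foot},
\[
\mathbb E\bigl[\langle Y,p_{L_l}\rangle\langle Y,p_{L_{l'}}\rangle\bigr]=\langle p_{L_l},p_{L_{l'}}\rangle=\min(\omega_{L_l},\omega_{L_{l'}}).
\]
So $(\langle Y,p_{L_l}\rangle)_l$ has the same law as $(b(\omega_{L_l}))_l$. For $v\in I(L_0)$, we have $\mathbb E[Y_v\langle Y,p_{L_l}\rangle]=(p_{L_l})_v=0$, because $L_0$ contains both $0$ and $p_{L_l}$. Hence $a_{L_0}(\sgn Y)$ is independent of $(\langle Y,p_{L_l}\rangle)_l$, and its mean is $\bar a_{L_0}$. Each chain therefore contributes equally to the two expectations.
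\end{proof}

\section{A formula for Borel sums}\label{sec:borel}

In this section we show that the cycle $X(a,\sigma)$ computes the Borel sum along $\gamma_\sigma$.

\subsection{A change of test function}

Suppose first that $\Phi=\prod_v\Phi_v$. To $[L]$ we attach the tensor product of the distributions $\Phi_v(y_v+i0)$ for $v\notin I(L)$ and $\psi\mapsto2\pi i\operatorname{Res}_{\lambda_v(L)}(\Phi_v\psi)$ for $v\in I(L)$. The residue uses only a finite jet of $\psi$. Extending linearly in $\Phi$ and $X$, we obtain a distribution $\Phi_X$ on $\R^n$.

Let $m_0$ bound the orders of the poles of all $\Phi_v$, and put $m_1:=n(m_0+1)$. By periodicity,
\begin{equation}\label{eq:order}
|\Phi_X(\psi)|\le C\sup_L|x_L|\sum_{x\in\Z^n}\|\psi\|_{C^{m_1}(x+[-1,1]^n)}.
\end{equation}
Fix an integer $\ell$ such that $s:=\ell-n/2>m_1$. For $\RE h>0$ and $\xi\ge0$, define
\[
I_X(h):=\frac{\sqrt{\det B}}{(\pi h)^{n/2}}\Phi_X\bigl(e^{-|y|^2/h}\bigr),\qquad
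K_X(\xi):=\frac{\sqrt{\det B}}{\pi^{n/2}\Gamma(s+1)}\Phi_X\bigl((\xi-|y|^2)_+^s\bigr).
\]
The distribution $\Phi_{R_\varepsilon}$ is the boundary value of $\Phi$ from the side $\varepsilon$, so $I_{R_\varepsilon}=I_\varepsilon$. By \eqref{eq:order}, $K_X$ is continuous of polynomial growth, and
\begin{equation}\label{eq:laplace}
\int_0^\infty e^{-\xi/h}K_X(\xi)\,d\xi=h^{\ell+1}I_X(h).
\end{equation}

\begin{lem}\label{lem:origin}
There is a series $\varphi_a=\sum_jb_jh^{j/2}\in\C((h^{1/2}))$, depending only on the initial data $a$ of $X$ and linear in them, such that
\[
K_X(\xi)=\sum_jb_j\frac{\xi^{\ell+j/2}}{\Gamma(\ell+j/2+1)}
\]
for small $\xi>0$. We have $\varphi_{a(\varepsilon)}=\varphi_\varepsilon$, and $I_X\sim\varphi_a$ as $h\to0$ non-tangentially.
\end{lem}

\begin{proof}
Only flats through $0$ meet a small ball around $0$. There, $\Phi\prod_vy_v^{m_0}$ is holomorphic, and its Taylor series converges with all derivatives. Thus $\Phi_X$ is a convergent sum of homogeneous distributions, one for each monomial in the Laurent expansion of $\Phi$. A term of degree $j$ contributes a multiple of $\xi^{\ell+j/2}$ to $K_X$. Formula \eqref{eq:laplace} holds for this term alone, and it identifies the multiple with the corresponding coefficient of the formal integral. The last claim is Watson's lemma.
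\end{proof}

\begin{lem}\label{lem:strip}
The function $K_L^\pm:=K_{C_L^\pm}$ vanishes on $[0,\omega_L]$. Its restriction to $[\omega_L,\infty)$ extends continuously to the half-strip $\RE\xi\ge\omega_L$, $0\le\pm\IM\xi\le1$, and holomorphically to the interior. There it is bounded by $C(1+|\xi|)^C$, with $C$ independent of $L$.
\end{lem}

\begin{proof}
We may assume that $\Phi$ is a product. We treat the sign $+$; the other is the same with the sectors reflected. Put $p:=p_L$, and write the points of $L$ as $p+u$, so that $|p+u|^2=\omega_L+|u|^2$.

For $v\notin I(L)$, let $\Psi_v$ be an $(m_0+1)$-fold primitive of $\Phi_v$ along the $v$-th line of $C_L^+$. We take as base point a midpoint of consecutive points of $\Lambda$ nearest to $p_v$. The line passes below the poles to the left of $p_v$ and above the others. So $\Psi_v$ continues holomorphically to the interior of the double sector
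\[
\{p_v+\rho x\mid x\in\R,\ 0\le\arg\rho\le\pi/4\}.
\]
It is continuous on the closed double sector, since its singularities are at worst of type $y\log y$. By periodicity of $\Phi_v$, it is bounded in each horizontal strip by a polynomial in the distance to $p_v$, uniformly in $L$.

Take the residues, and integrate by parts $m_0+1$ times in each remaining variable. Then substitute $u=\rho x$ with $\rho:=(\xi-\omega_L)^{1/2}$. This writes $K_L^+(\xi)$, for $\xi\ge\omega_L$, as a sum over $0\le j\le m_1$ of terms
\[
\rho^{2(s-j)+\dim L}\int_{x\in L-p,\ |x|\le1}P_j(p,\rho x)\,(1-|x|^2)^{s-j}\prod_{v\notin I(L)}\Psi_v(p_v+\rho x_v)\,dx .
\]
The $P_j$ are polynomials whose degrees and coefficients are bounded independently of $L$. On the half-strip we have $0\le\arg\rho\le\pi/4$ and $\IM\rho\le1$, so this expression gives the extension and the bound. For $\xi\le\omega_L$, the test function and its derivatives up to order $m_1$ vanish on $L$.
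\end{proof}

\subsection{Branches of the Borel transform}

\begin{prop}\label{prop:sum}
If $\varphi_a\in\C[[h]]$, then $\varphi_a$ is summable and $\cS_\sigma\varphi_a=I_{X(a,\sigma)}$ for every $\sigma$.
\end{prop}

\begin{proof}
Let $X:=X(a,\sigma)$. For $\RE\xi>0$ and $0\le\pm\IM\xi\le1$, put
\[
K^\pm(\xi):=\sum_{\omega_L\le\RE\xi}a_L^\pm K_L^\pm(\xi).
\]
Both functions equal $K_X$ on the positive axis. We have $a_L^+=0$ whenever $\sigma(\omega_L)=1$. So $K^+$ can jump only along the vertical segments above points $\omega$ with $\sigma(\omega)=-1$. Likewise, $K^-$ can jump only below points with $\sigma(\omega)=1$. These are the slits of $U_\sigma$.

By Lemma \ref{lem:strip} and Morera's theorem, $K^+$ and $K^-$ glue holomorphically away from the slits. By Lemma \ref{lem:origin} and the hypothesis, the glued function $K$ extends to a fixed disc around $0$, vanishes to order at least $\ell$ at $0$, and satisfies $K^{(\ell)}=\widehat\varphi_a$ there. For small $r$, it is thus holomorphic on $U_\sigma$, with a polynomial bound independent of $\sigma$. Cauchy's estimate shows that $\varphi_a$ is summable.

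Now integrate by parts $\ell$ times. Each semicircle can then be flattened onto the real axis, since $K$ is continuous up to the axis from that side. By \eqref{eq:laplace},
\[
\cS_\sigma\varphi_a=h^{-\ell-1}\int_{\gamma_\sigma}e^{-\xi/h}K(\xi)\,d\xi=h^{-\ell-1}\int_0^\infty e^{-\xi/h}K_X(\xi)\,d\xi=I_X .\qedhere
\]
\end{proof}

\begin{prop}\label{prop:general}
Suppose $\varphi:=\sum_\varepsilon\Omega_\varepsilon\varphi_\varepsilon$ lies in $\C[[h]]$. Then $\varphi$ is summable and $\cS_\Br\varphi=\sum_\varepsilon\Omega_\varepsilon I_\varepsilon$.
\end{prop}

\begin{proof}
We have $\varphi=\varphi_{\bar a}$. Proposition \ref{prop:sum} gives $\cS_\sigma\varphi=\sum_La_L^+I_{C_L^+}$, where the $a_L^+$ are the coefficients of $X(\bar a,\sigma)$. They are uniformly bounded, and $\sum_L|I_{C_L^+}(h)|<\infty$ by Lemma \ref{lem:strip} and \eqref{eq:laplace}. So we may take expectations term by term and apply Proposition \ref{prop:brown}.
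\end{proof}

\section{Proofs of the main theorems}\label{sec:proof}

\subsection{The Brownian sum}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{prop:general} to \eqref{eq:Phi}. By Proposition \ref{prop:habiro} and \eqref{eq:IZ},
\[
\cS_\Br\bigl(2q^{\Delta/4}(q^{1/2}-q^{-1/2})J_{M,\zeta}\bigr)=q^{\Delta/4}\Zh^\Br_\Gamma(q).
\]
Lemma \ref{lem:module} removes the convergent factor. The remaining claims follow from Lemmas \ref{lem:laurent} and \ref{lem:origin}.
\end{proof}

Lemma \ref{lem:origin} also shows that each $\Zh^\varepsilon_\Gamma$, and hence $\Zh_\Gamma$, has the same expansions as $\Zh^\Br_\Gamma$ at all roots of unity. We use this below.

\subsection{The half-sum for non-Seifert manifolds}\label{subsec:half}

\begin{proof}[Proof of Theorem \ref{thm:false}(1)]
For Seifert homology spheres, the formula in Conjecture \ref{conj:GMP} is the theorem of \cite{AM}. Suppose that $M$ is not Seifert fibered.

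\textbf{Step 1: reduction to nodes.}
After blowing down, every vertex of degree at most $2$ has weight at most $-2$. There are $N\ge2$ \emph{nodes}, that is, vertices of degree at least $3$. They form a tree, whose edges are the chains between them. Let $e_v\ge1$ be the degree of $v$ in this tree. The chains from $v$ to leaves have determinants $d\ge2$, which are pairwise coprime because $M$ is a homology sphere \cite{EN}.

Up to a power of $q=e^{-h}$, the series $\Zh^\varepsilon_\Gamma$ is the integral $I_\varepsilon$ of the datum $(B,F)$. Integrate out the variables which are not nodes. Up to another power of $q$, we get the integral of the datum $(A,\prod_vG_v)$, where
\[
A(y)=\sum_va_vy_v^2-2\sum_{\text{edges }uv}b_{uv}y_uy_v,\qquad
G_v(y)=(2i\sin y)^{2-\deg v}\prod_d2i\sin\frac yd,
\]
and $a_v,b_{uv}>0$. All its formal integrals equal $\psi:=2q^{c}(q^{1/2}-q^{-1/2})J_{M,1}$ for some $c\in\Q$.

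For real $x$, we have $G_v(ix)=\pm g_v(x)$, where $g_v(x):=(2\sinh x)^{2-\deg v}\prod_d2\sinh(x/d)$. The function $x^{e_v}g_v(x)$ is even, analytic on $\R$, and positive for $x\neq0$. As $x\to+\infty$, we have $g_v(x)\sim e^{-r_vx}$, where
\[
r_v=e_v-2+\sum_d(1-1/d)>0 .
\]
For $e_v=1$, this inequality uses two coprime determinants.

\textbf{Step 2: the lateral sums.}
For small $\delta>0$, $0<\theta<\pi$ and $|\arg h-2\theta|<\pi/2$, put
\[
S(h):=\frac{\sqrt{\det A}}{(\pi h)^{N/2}}\int_{e^{i\theta}(\R^N+i\delta\varepsilon)}e^{-A(y)/h}\prod_vG_v(y_v)\,dy .
\]
This defines a holomorphic function for $-\pi/2<\arg h<5\pi/2$. For constant $\sigma=\pm1$, we have $X(a(\varepsilon),\sigma)=\sum_{L\ni0}a_L(\varepsilon)C_L^\pm$. This is a product of lines with slope of sign $\pm$, passing $0$ on the sides $\varepsilon_v$. By Proposition \ref{prop:sum}, the lateral sums of $\psi$ at $h>0$ are therefore $S(h)$ and $S(e^{2\pi i}h)$. In the second, the reversal of the contours cancels the sign from $h^{-N/2}$. In particular, $S$ does not depend on $\varepsilon$.

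In the sector $0\le\arg h\le2\pi$, the function $S$ grows at most polynomially as $h\to0$; to see this, take $\delta=|h|^{1/2}$. The $G_v$ decay exponentially along the contours. Expanding $e^{-A/h}$ and then taking $\theta=\pi/2$ gives, uniformly in this sector as $h\to\infty$,
\begin{equation}\label{eq:infty}
S(h)\sim c_0\sum_{j\ge0}\mu_jh^{-N/2-j},\qquad
\mu_j:=\frac1{j!}\int_{\R^N+i\delta\varepsilon}A(x)^j\prod_vg_v(x_v)\,dx,\qquad c_0\ne0 .
\end{equation}

\textbf{Step 3: the size of $\mu_j$.}
Put $\nu_0:=\min_vr_v^2/4a_v$. We claim that, for large $j$,
\begin{equation}\label{eq:moments}
j^{-C}j!\,\nu_0^{-j}\le|\mu_j|\le C\,\Gamma(j+\tfrac12)\,\nu_0^{-j}.
\end{equation}

Change the signs of all $x_v$ on one side of an edge. This changes the signs of that $b_{uv}$ and of $\prod_vg_v$, and it changes $\varepsilon$, on which $\mu_j$ does not depend. Averaging over all such changes gives
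\[
\mu_j=\pm\int_{\R^N}\Bigl[e^{\sum_va_vx_v^2}\prod_{uv}\sinh(2b_{uv}x_ux_v)\Bigr]_{2j}\prod_vg_v(x_v)\,dx,
\]
where $[\,\cdot\,]_{2j}$ is the homogeneous part of degree $2j$. This part is $\prod_vx_v^{e_v}$ times a polynomial in the $x_v^2$ with non-negative coefficients. So the integrand has no poles, and all its terms are non-negative. Choose $v$ attaining $\nu_0$. Keep only the linear term of each $\sinh$ and the term $(a_vx_v^2)^{j-N+1}/(j-N+1)!$ of the exponential. Stirling's formula then gives the lower bound.

For the upper bound, write $\|x\|:=A(x)^{1/2}$, and let $D(x)$ be the distance from $x$ to the union of the coordinate axes. Vectors $x',x''$ on two different axes satisfy
\[
\|x'+x''\|\le\|x'\|+\|x''\|-c_1\min(\|x'\|,\|x''\|)
\]
for a constant $c_1>0$. Apply this to the two largest components of $x$, and use $r_v\ge2\sqrt{\nu_0a_v}$. We obtain
\[
\sum_vr_v|x_v|\ge2\sqrt{\nu_0}\,\|x\|+c_2D(x),\qquad c_2>0 .
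\]
The integral of $e^{-c_2D}$ over a shell $R\le\|x\|\le R+1$ is bounded independently of $R$. Also $|A(x+i\delta\varepsilon)|\le(\|x\|+C)^2$. Hence
\[
|\mu_j|\le\frac C{j!}\int_0^\infty(R+C)^{2j}e^{-2\sqrt{\nu_0}R}\,dR\le C'\frac{(2j)!}{j!\,(4\nu_0)^j},
\]
which proves \eqref{eq:moments}.

\textbf{Step 4: the contradiction.}
Put $H(h):=\cS_\half\psi=\frac12\bigl(S(h)+S(e^{2\pi i}h)\bigr)$ for $h>0$. Suppose that $\cS_\half J_{M,1}$, and hence $H$, is a $q$-series. It is non-zero because $H\sim\psi$ at $0$, and it tends to $0$ at infinity by \eqref{eq:infty}. So $H=c_3e^{-\nu h}(1+O(e^{-h}))$ at infinity, with $c_3\ne0$ and $\nu>0$. For a large integer $l$, Cauchy's theorem gives
\[
2\int_0^Rh^{l+1/2}H(h)\,dh=-\int_{|h|=R,\ 0\le\arg h\le2\pi}h^{l+1/2}S(h)\,dh .
\]
The left-hand side converges as $R\to\infty$. Insert \eqref{eq:infty} on the right.

If $N$ is even, all exponents lie in $\frac12+\Z$. The first non-zero $\mu_j$ then makes the right-hand side unbounded, a contradiction.

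If $N$ is odd, only the term in $h^{-1}$ contributes to the limit. Therefore
\[
\pi|c_0\mu_j|=\Bigl|\int_0^\infty h^{j+N/2-1}H(h)\,dh\Bigr|\sim|c_3|\,\Gamma(j+N/2)\,\nu^{-j-N/2}\qquad(j\to\infty).
\]
The lower bound in \eqref{eq:moments} forces $\nu\le\nu_0$. The upper bound then gives $\Gamma(j+N/2)=O(\Gamma(j+\frac12))$, which is false for $N\ge3$.
\end{proof}

\subsection{An explicit counterexample}

\begin{proof}[Proof of Theorem \ref{thm:false}(2) and of \eqref{eq:eta}]
Here $\Delta=0$. The matrix $A$ has diagonal entries $37/6$, $1/6$ and off-diagonal entries $-1$, so $B$ is positive definite with determinant $1$. Integrate out the four leaves and substitute $y=6x$. This gives $\Zh^\varepsilon_\Gamma=q^{5/12}I_\varepsilon$ for the datum $(6Q,g(x_1)g(x_2))$, where
\[
Q(x)=x_1^2+(x_2-6x_1)^2,\qquad g(x)=\frac{i\sin2x}{\cos3x}.
\]
Its formal integral is $\psi=2q^{-5/12}(q^{1/2}-q^{-1/2})J_{M,1}$.

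Let $\chi=\left(\frac{12}{\cdot}\right)$. This character is even and satisfies $\chi(m+6)=-\chi(m)$. For $\pm\IM x>0$, we have $g(x)=\mp\sum_{m>0}\chi(m)e^{\pm imx}$. With $Q^*(m):=(m_1+6m_2)^2+m_2^2$, it follows that
\begin{align*}
f(\tau)=\tfrac12(I_{++}+I_{+-})&=\frac14\sum_{m\in\Z^2}\sgn(m_1m_2)\chi(m_1)\chi(m_2)q^{Q^*(m)/24},\\
I_{++}-I_{+-}&=\frac12\sum_{m\in\Z^2}\chi(m_1)\chi(m_2)q^{Q^*(m)/24}=-2\eta(\tau)^2,
\end{align*}
where $\eta(\tau)=\sum_{m>0}\chi(m)q^{m^2/24}$ is Dedekind's function. The two quadrants with equal signs have total solid angle $\frac12+\frac1\pi\arctan6$. This proves \eqref{eq:eta}.

We now compute $X(a,\sigma)$. The poles of $g$ are simple and lie at $\pi m/6$ with $\chi(m)\ne0$, where $2\pi i\operatorname{Res}g=\pi\chi(m)/\sqrt3$. Flats which use other points of $\Lambda$ contribute nothing and do not affect the remaining coefficients, so we omit them. Then $\R^2$ is the only flat through $0$.

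Let $\mathsf P$ be the mean of $\R+i0$ and $\R-i0$. Let $\mathsf r_m$ be $-\frac12\sgn m$ times the circle around $\pi m/6$. The point nearest to $0$ satisfies $x_2=6x_1$ on a line with fixed $x_1$, and $37x_1=6x_2$ on a line with fixed $x_2$. Put
\[
\kappa_1:=\sgn\bigl(m_2(m_2-6m_1)\bigr),\qquad\kappa_2:=\sgn\bigl(m_1(37m_1-6m_2)\bigr).
\]
Neither vanishes, since $m_1$ and $m_2$ are odd. We have $C^\pm_{\R^2}=(\mathsf P\pm\sum\mathsf r_{m_1})\times(\mathsf P\pm\sum\mathsf r_{m_2})$. Up to non-zero scalars, the cycles $C_L^\pm$ of the lines are
\[
\mathsf r_{m_1}\times\Bigl(\mathsf P\pm\sum_{m_2}\kappa_1\mathsf r_{m_2}\Bigr),\qquad
\Bigl(\mathsf P\pm\sum_{m_1}\kappa_2\mathsf r_{m_1}\Bigr)\times\mathsf r_{m_2}.
\]
Let $\sigma_1,\sigma_2,\sigma_0$ be the values of $\sigma(\omega_L)$ on the line $x_1=\pi m_1/6$, on the line $x_2=\pi m_2/6$, and on their intersection. We claim that
\begin{align*}
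X(a,\sigma)={}&\mathsf P\times\mathsf P+\sum_{m_1}\sigma_1\,\mathsf r_{m_1}\times\mathsf P+\sum_{m_2}\sigma_2\,\mathsf P\times\mathsf r_{m_2}\\
&+\sum_{m_1,m_2}\bigl(1-\kappa_1(1-\sigma_0\sigma_1)-\kappa_2(1-\sigma_0\sigma_2)\bigr)\,\mathsf r_{m_1}\times\mathsf r_{m_2}.
\end{align*}
Indeed, expand the right-hand side in the cycles listed above with sign $\pm$. The plane has coefficient $1$, the lines have coefficients $\sigma_j\mp1$, and $\mathsf r_{m_1}\times\mathsf r_{m_2}$ has coefficient $(\kappa_1\sigma_1+\kappa_2\sigma_2)(\sigma_0\mp1)$. So the conditions of Lemma \ref{lem:chain} hold.

For both averages, $\mathbb E\sigma_j=0$. The value $\omega_L$ at the intersection exceeds its values on the two lines, so $\mathbb E[\sigma_0\sigma_j]$ is a constant $\varrho$ for $j=1,2$. It equals $1$ for the half-sum and $1/2$ for the median. The cycle $\mathsf P\times\mathsf P$ contributes $f(\tau)$. With $\tilde q:=e^{-2\pi i/\tau}$, Proposition \ref{prop:sum} gives
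\[
\cS\psi=f(\tau)+\frac i{4\tau}\sum_{m\in\Z^2}\sgn(m_1m_2)\bigl(1-(1-\varrho)(\kappa_1+\kappa_2)\bigr)\chi(m_1)\chi(m_2)\,\tilde q^{\,Q(m)/24}.
\]

In the coordinates $(u,v):=(m_1,m_2-6m_1)$, we have $Q=u^2+v^2$ and $\chi(m_1)\chi(m_2)=-\chi(u)\chi(v)$. Both are invariant under $(u,v)\mapsto(-v,u)$. The factors
\[
\sgn(m_1m_2)\kappa_1=\sgn(uv),\qquad\sgn(m_1m_2)\kappa_2=\sgn\bigl((6u+v)(u-6v)\bigr)
\]
change sign under this map, so the terms with $\kappa_1$ and $\kappa_2$ sum to zero. Since $Q(m_1,m_2)=Q^*(m_2,-m_1)$, what remains is
\[
\cS\psi=f(\tau)-\frac i\tau f\Bigl(-\frac1\tau\Bigr).
\]
By Lemma \ref{lem:module}, this is the stated formula. As $f\ne0$, Conjecture \ref{conj:GMP} fails.

Finally, let $\tau\to2/k$ non-tangentially, with $k\ge3$ odd. The term $f(\tau)$ contributes exactly $J_M(e^{4\pi i/k})$ to the limit of $\cS J_{M,1}$. At the same time $\tilde q\to-1$, so $|f(-1/\tau)|\to4|J_M(-1)|$. Habiro's expansion shows that $J_M(-1)$ is an integer congruent to $J_M(1)=1$ modulo $2$. The second term therefore has a non-zero limit, and Conjecture \ref{conj:CG} fails at $2/k$.
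\end{proof}

\end{document}
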